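\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathscr{D}}
\newcommand{\Rem}{\mathcal{R}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Continuous solvability and condition (P)]{On local continuous solvability of equations associated to complex vector fields and to operators of principal type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35A01; Secondary 35F05, 35B45, 26E10}

\begin{abstract}
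Let $P$ be a first order linear differential operator in $\R^N$ with smooth complex coefficients and nonvanishing principal part. The Nirenberg--Treves condition (P) governs the local solvability of $Pu=f$ in $L^p$ for $1<p<\infty$, but not for $p=\infty$. We settle this endpoint. Write the principal part as $\partial_t+ib(x,t)\cdot\nabla_x$. We show that continuous data have continuous local solutions if and only if bounded data have bounded local solutions, and that this happens exactly when (P) holds and, for some $r,T>0$,
\[
\sup_{|x|<r,\ |t|<T}\ \int_{-T}^{T}\log^+\frac{\min\big\{\int_{-T}^t|b(x,\tau)|\,d\tau,\ \int_t^T|b(x,\tau)|\,d\tau\big\}}{\big|\int_t^{t'}|b(x,\tau)|\,d\tau\big|}\,dt'<\infty .
\]
We deduce the corresponding characterization for operators of principal type of any order in the plane. We also show that (P) alone suffices for coefficients in a Denjoy--Carleman class if and only if that class is quasianalytic.
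\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^N$, $N=n+1\ge2$, be an open set containing the origin, and let
\[
P=\sum_{j=1}^N a_j(y)\partial_j+c(y)
\]
be an operator with smooth complex coefficients in $\Omega$ such that $(a_1(0),\dots,a_N(0))\ne0$. We ask when the equation
\begin{equation}\label{eq}
Pu=f
\end{equation}
has a continuous solution near the origin for every continuous $f$. Solutions are always understood in the sense of distributions.

Continuous solvability is well understood in the presence of ellipticity. Following the work of Bourgain and Brezis \cite{BB} and of De Pauw and Pfeffer \cite{PP} on the divergence, Moonens and Picon \cite{MP1,MP2} described the distributions $f$ for which $A^*(x,D)v=f$ has a continuous local solution, when $A(x,D)$ is elliptic and canceling. All bounded functions are among them. Their proof rests on an $L^1$ Sobolev inequality of Hounie and Picon \cite{HP}, which fails for every non-elliptic operator. A single vector field is the first case beyond that theory. It is never elliptic if $N\ge3$, it gains no derivative in general, and \eqref{eq} may have no solution at all.

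Dividing by a nonvanishing coefficient and straightening the real part of the resulting vector field, we may assume that, in coordinates $y=(x,t)\in\R^n\times\R$,
\begin{equation}\label{normal}
P=L+c,\qquad L=\partial_t+i\sum_{j=1}^n b_j(x,t)\partial_{x_j},
\end{equation}
with $b=(b_1,\dots,b_n)$ real. \emph{Condition} (P) of Nirenberg and Treves \cite{NT} holds at the origin if $b(x,\cdot)$ does not change direction, that is, if
\begin{equation}\label{condP}
b(x,t)\cdot b(x,t')=|b(x,t)|\,|b(x,t')|\qquad\text{for all small }x,t,t'.
\end{equation}
An operator of any order with principal symbol $p$ is \emph{of principal type} at the origin if $\nabla_\xi p(0,\xi)\ne0$ at every real zero $\xi\ne0$ of $p(0,\cdot)$. Condition (P) is defined for all such operators, and its role is the following; see \cite{NT}, \cite{Ho78} and \cite[Sections 26.4 and 26.11]{Ho}.

\begin{Theorem}\label{thm.NT}
Let $P$ be a differential operator with smooth coefficients, of principal type at the origin.
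\begin{enumerate}
\item[(a)] If the origin has a neighborhood $U$ such that $\calD(U)\subseteq P\calD'(U)$, then $P$ satisfies \textup{(P)} near the origin.
\item[(b)] If $P$ satisfies \textup{(P)} near the origin, then the origin has a neighborhood $U$ such that for every $f\in C^\infty(\R^N)$ there is $u\in C^\infty(\R^N)$ with $Pu=f$ in $U$.
\end{enumerate}
\end{Theorem}

For first order operators, (P) also gives local solutions in $L^p$ for data in $L^p$ when $1<p<\infty$. This is due to Treves \cite{T} for $p=2$ and to Hounie and Perdig\~ao de Lemos \cite{HL} in general. Examples going back to Hounie and Tavares show that the statement is false for $p=\infty$, and Hounie and da Silva \cite{HS} obtained a substitute in the plane with solutions of bounded mean oscillation; see \cite[Chapter IV]{BCH}. Particular classes of planar fields have been treated in connection with the similarity principle. We mention Berhanu, Hounie and Santiago \cite{BHS} and, for bounded or H\"older solutions in the hypocomplex case, Campana, Dattori da Silva and Meziani \cite{CDM} and Meziani \cite{Me}. To our knowledge no necessary and sufficient condition was known, even in the plane.

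To state one, let $B_r\subset\R^n$ be the open ball of radius $r$ centered at $0$, and put
\[
W(x;t,t')=\Big|\int_t^{t'}|b(x,\tau)|\,d\tau\Big|,\qquad d_T(x,t)=\min\{W(x;-T,t),W(x;t,T)\}.
\]

\begin{Definition}
We say that $L$ satisfies \emph{condition} (L) at the origin if, for some $r,T>0$,
\[
\Lambda(r,T):=\sup_{x\in B_r,\ |t|<T}\ \int_{-T}^T\log^+\frac{d_T(x,t)}{W(x;t,t')}\,dt'<\infty .
\]
The integrand is taken to be $0$ if $d_T(x,t)=0$, and $+\infty$ if $W(x;t,t')=0<d_T(x,t)$.
\end{Definition}

Note that $\Lambda$ is nondecreasing in $r$ and in $T$. Below, $P^t$ is the formal transpose of $P$, and a \emph{ball} $U\subset\R^N$ is always open and centered at the origin.

\begin{Theorem}\label{mainthm}
For $P$ as in \eqref{normal}, the following properties are equivalent.
\begin{enumerate}
\item[(i)] There are a ball $U$ and $C>0$ such that, for every $f\in C(\overline U)$, equation \eqref{eq} has in $U$ a solution $u\in C(\overline U)$ with $\|u\|_\infty\le C\|f\|_\infty$.
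\item[(ii)] The same holds with $L^\infty(U)$ in place of $C(\overline U)$.
\item[(iii)] For every $f$ continuous near the origin, equation \eqref{eq} has a bounded solution in some neighborhood of the origin.
\item[(iv)] There are a ball $U$ and $C>0$ such that $\|\varphi\|_{1}\le C\|P^t\varphi\|_{1}$ for all $\varphi\in\calD(U)$.
\item[(v)] $L$ satisfies \textup{(P)} and \textup{(L)} at the origin.
\end{enumerate}
\end{Theorem}

In particular (v) does not depend on the choice of the normal form \eqref{normal}. The meaning of (L) is as follows. Under (P), a first integral maps each two-dimensional orbit of $L$ onto a strip, in which $L$ becomes a multiple of $\bar\partial$. The function $W$ measures distances across the strip, and $d_T$ is the distance to its edges. Condition (L) limits the concentration of Lebesgue measure inside the strip and asks nothing at the edges. For instance, $\partial_t+ie^{-1/|t|^\alpha}\partial_x$ satisfies (L) if and only if $\alpha<1$, whereas the field obtained by replacing the coefficient by $0$ for $t<0$ satisfies it for every $\alpha>0$.

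In the plane we can allow any order. Let $P$ be of order $m\ge2$ and of principal type at $0\in\R^2$. After a linear change of variables $p(0,(0,1))\ne0$, and the real roots of $\lambda\mapsto p(0,(1,\lambda))$ are simple. They extend to smooth complex roots $\lambda_1(y),\dots,\lambda_K(y)$ of $p(y,(1,\cdot))$. We call $L_j=\partial_2-\lambda_j\partial_1$, $1\le j\le K$, the \emph{characteristic vector fields} of $P$.

\begin{Theorem}\label{thm.plane}
For such an operator $P$, the following properties are equivalent.
\begin{enumerate}
\item[(i)] There is a ball $U$ such that, for every $f\in C(\overline U)$, equation \eqref{eq} has in $U$ a solution $u\in C^{m-1}(\overline U)$.
\item[(ii)] For every $f$ continuous near the origin, equation \eqref{eq} has a solution of class $W^{m-1,\infty}$ in some neighborhood of the origin.
\item[(iii)] Each characteristic vector field of $P$ satisfies \textup{(P)} and \textup{(L)} at the origin.
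\end{enumerate}
\end{Theorem}

Our last result determines the regularity under which (P) alone is the answer. Denjoy--Carleman classes are recalled in Section~\ref{sec.qa}. The real analytic class is quasianalytic, and the Gevrey classes of index larger than one are not.

\begin{Theorem}\label{thm.qa}
Let $C_\mu$ be a Denjoy--Carleman class. If it is quasianalytic, then for operators with coefficients in $C_\mu$ the properties in Theorems \ref{mainthm} and \ref{thm.plane} are equivalent to \textup{(P)}. If it is not, there is a planar vector field with coefficients in $C_\mu$ which satisfies \textup{(P)} and has none of the properties in Theorem \ref{mainthm}.
\end{Theorem}

We do not treat operators of order at least two in three or more variables, nor non-elliptic systems.

The core of the paper is the $L^1$ inequality of Section~\ref{sec.L1}. The reduction to two-dimensional orbits and the Cauchy kernel of a first integral are classical tools in this subject \cite{T,HL,BCH}. That kernel is too large near the edges of the strip, so we subtract from it a kernel whose pole is reflected across the nearest edge. Holomorphic corrections of the Cauchy kernel are familiar from the $\bar\partial$ problem with Carleson data \cite{J}. Here a plain reflection is enough, thanks to a Glaeser type inequality that holds uniformly on all orbits. The orbits are then glued together by averaging along the flow of the vector field $\int_{-T}^Tb(x,t)\,dt$. In Section~\ref{sec.main} we pass from bounded to continuous solutions with the Gaussian operator of Baouendi and Treves \cite{BT}. Theorems \ref{thm.plane} and \ref{thm.qa} are proved in Sections \ref{sec.plane} and \ref{sec.qa}.

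\section{Preliminaries and notations}

We write $Q_{r,T}=B_r\times(-T,T)$, and $\zeta\cdot\zeta'=\sum\zeta_j\zeta_j'$, $[\zeta]^2=\zeta\cdot\zeta$ for $\zeta,\zeta'\in\C^n$. The notation $F\lesssim G$ means $F\le CG$ with an \emph{absolute} constant $C$. Since all statements are local, we may assume that the coefficients of our operators are defined on $\R^N$. A continuous function on a closed ball has a continuous extension to $\R^N$ with the same supremum norm. Hence every solvability property below passes from a ball to all smaller balls.

The first lemma is a well known consequence of Theorem \ref{thm.NT}.

\begin{Lemma}\label{lem.Z}
Assume that $L$ satisfies \textup{(P)} at the origin.
\begin{enumerate}
\item[(a)] For every smooth $c$ there is a smooth $g$ such that $L+c=e^{-g}Le^{g}$ near the origin.
\item[(b)] There is a smooth $\C^n$-valued map $Z$ such that $LZ=0$ near the origin and $Z_x(0)=I$.
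\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), solve $Lg=c$. For (b), Borel's lemma gives a smooth $\widetilde Z$ such that $\widetilde Z(x,0)=x$ and $L\widetilde Z$ vanishes to infinite order on $\{t=0\}$. If $\chi\in\calD(\R)$ equals $1$ near $0$, then $f_\varepsilon=\chi(t/\varepsilon)L\widetilde Z$ tends to $0$ in $C^\infty(\R^N)$ as $\varepsilon\to0$. Let $U$ be as in Theorem \ref{thm.NT}(b). The operator $L$ maps $C^\infty(\R^N)$ onto its quotient by the functions vanishing in $U$. By the open mapping theorem we can solve $Lu_\varepsilon=f_\varepsilon$ in $U$ with $\nabla u_\varepsilon(0)\to0$. For small $\varepsilon$, the map $\widetilde Z-u_\varepsilon$ is annihilated by $L$ near the origin and has an invertible $x$-differential at $0$. Multiply it by the inverse of that matrix.
\end{proof}

The next two lemmas concern differential operators of any order.

\begin{Lemma}\label{lem.baire}
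Let $k\ge0$. Assume that for every $f$ continuous near the origin, \eqref{eq} has a solution of class $W^{k,\infty}$ near the origin. Then there are a ball $U$ and $C>0$ such that every $f\in C(\overline U)$ equals $Pu$ in $U$ for some $u$ with $\|u\|_{W^{k,\infty}(U)}\le C\|f\|_\infty$.
\end{Lemma}

\begin{proof}
Let $U_j$ be the ball of radius $1/j$. Let $F_j$ be the set of $f\in C(\overline{U_1})$ which equal $Pu$ in $U_j$ for some $u$ with $\|u\|_{W^{k,\infty}(U_j)}\le j$. These sets are convex and symmetric, they are closed by weak$^*$ compactness, and they cover $C(\overline{U_1})$. By Baire's theorem one of them is a neighborhood of $0$.
\end{proof}

\begin{Lemma}\label{lem.iter}
Let $U$ be a ball and let $X$ be $L^\infty(U)$ or $C^k(\overline U)$. Assume that to every $f\in C(\overline U)$ with $\|f\|_\infty\le1$ there corresponds $u\in X$ with $\|u\|_X\le C$ and $Pu-f\in C(\overline U)$. Assume also one of the following:
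\begin{enumerate}
\item[(a)] one always has $\|Pu-f\|_\infty\le\frac12$;
\item[(b)] one always has $\|Pu-f\|_{C^{1/2}(\overline U)}\le C$, and every polynomial belongs to $PC^\infty(\overline U)$.
\end{enumerate}
Then every $f\in C(\overline U)$ equals $Pu$ for some $u\in X$ with $\|u\|_X\le C'\|f\|_\infty$.
\end{Lemma}

\begin{proof}
In case (a), apply the assumption to the successive errors and sum the resulting series. In case (b), the errors $Pu-f$ form a precompact subset of $C(\overline U)$. So there are finitely many polynomials $Pv_1,\dots,Pv_J$, with $v_j\in C^\infty(\overline U)$, such that each error lies within $\frac12$ of one of them. Subtracting the corresponding $v_j$ from $u$, we are in case (a).
\end{proof}

\section{Vector fields satisfying condition (P)}\label{sec.P}

In this section and the next, $L$ satisfies (P) at the origin and $Z$ is given by Lemma \ref{lem.Z}. Let $R\ge2$ be a number, which will be fixed after Lemma \ref{lem.leaf}. Choose a neighborhood of the origin in which \eqref{condP} holds, $LZ=0$ and $\|Z_x-I\|\le\frac1{30}$. Let $M$ be a bound there for $|b|$ and for the operator norms of $D_xb$ and $D_x^2b$. We call $(r,T)$ \emph{admissible} if this neighborhood contains $\overline{Q_{3r,T}}$ and if $\kappa:=2MT$ satisfies
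\[
3R\kappa\le r,\qquad 30\,nR\kappa\le1 .
\]
For each small $r$, this is the case for all small $T$. Fix an admissible pair.

\subsection{A reference vector field}
For $x\in B_{3r}$ put
\[
V_t(x)=\int_{-T}^tb(x,\tau)\,d\tau,\qquad V=V_T,\qquad G=\{x\in B_{3r}:V(x)\ne0\}.
\]
Then $V_t$ and its first two differentials are bounded by $\kappa$. By \eqref{condP} we have $|V(x)|=W(x;-T,T)$, so $b(x,\cdot)=0$ on $[-T,T]$ when $x\notin G$. For $x\in G$ we have
\[
b=\beta V,\quad V_t=hV,\qquad\text{where}\quad \beta=\frac{b\cdot V}{|V|^2}\ge0,\quad h(x,t)=\int_{-T}^t\beta(x,\tau)\,d\tau .
\]
The functions $\beta$ and $h$ are smooth, and $h(x,\cdot)$ increases from $0$ to $1$. Setting $d=\min\{h,1-h\}$, we get
\begin{equation}\label{ratio}
\frac{d(x,t)}{|h(x,t)-h(x,t')|}=\frac{d_T(x,t)}{W(x;t,t')} .
\end{equation}

Let $\Phi_s$ be the flow of $V$. For $|s|\le3R$ it maps $B_{2r}$ diffeomorphically onto a set lying between $B_r$ and $B_{3r}$, and it preserves $G$ and its complement. For $x\in B_{2r}$ and $|s|\le R$, Liouville's formula and Gronwall's lemma give
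\begin{equation}\label{flow}
\tfrac12\le\det D\Phi_s(x)\le2,\qquad |V(\Phi_sx)-V(x)|\le(e^{1/30}-1)|V(x)| .
\end{equation}

\subsection{The geometry of one orbit}\label{sec.orbit}
Fix $x\in G\cap B_{2r}$ and let $\Sigma=[-R,R]\times[-T,T]$. We write $\beta(s,t)$, $h(s,t)$, $d(s,t)$ for the values of $\beta,h,d$ at $(\Phi_sx,t)$, and we set
\[
\ell=\partial_t+i\beta(s,t)\partial_s,\qquad z(s,t)=\frac{V(x)\cdot Z(\Phi_sx,t)}{|V(x)|^2}.
\]
For smooth $\varphi$ we have $\ell[\varphi(\Phi_sx,t)]=(L\varphi)(\Phi_sx,t)$. Hence $\ell z=0$. Moreover \eqref{flow} and the bound on $Z_x-I$ give
\begin{equation}\label{zs}
|z_s-1|\le\tfrac1{10}\qquad\text{on }\Sigma .
\end{equation}
For $p=(s,t)$ and $q=(s',t')$ in $\Sigma$ we define the (non-symmetric) quantity
\[
D(p,q)=|s-s'|+|h(s,t)-h(s,t')| .
\]

\begin{Lemma}\label{lem.geo}
Let $p=(s,t)$ and $q=(s',t')$ belong to $\Sigma$.
\begin{enumerate}
\item[(a)] One has $\frac12D(p,q)\le|z(q)-z(p)|\le2D(p,q)$, and therefore $D(p,q)\le4D(q,p)$.
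\item[(b)] If $\delta\ge0$ and $\pm(t'-t)\ge0$, then $|z(q)-z(p)\mp i\delta|\ge\frac12(D(p,q)+\delta)$.
\item[(c)] One has $d(s,t)\le2d(s',t)+8\kappa^2(s-s')^2$.
\item[(d)] For every Borel function $\Theta\ge0$ and every fixed $q$,
\[
\int_\Sigma\beta(p)\,\Theta(D(p,q))\,dp\le\int_{-2R}^{2R}\int_{-1}^1\Theta(|\xi|+|\eta|)\,d\eta\,d\xi .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Integrate $dz$ from $p$ to $(s,t')$ and then to $q$. Since $z_t=-i\beta z_s$ and $\beta\ge0$, \eqref{zs} gives
\[
z(q)-z(p)=(s'-s)(1+\theta_1)-i\,[h(s,t')-h(s,t)](1+\theta_2),\qquad|\theta_1|,|\theta_2|\le\tfrac1{10}.
\]
The bracket has the sign of $t'-t$, and $\frac1{\sqrt2}-\frac1{10}>\frac12$. This proves (a) and (b).

Let $Y$ denote differentiation along $V$. Then $|YV_t|\le\kappa|V|$ and
\[
|Y^2V_t|=\big|D^2V_t[V,V]+DV_t\,DV\,V\big|\le2\kappa^2|V| ,
\]
and these bounds apply to $V=V_T$ as well. Differentiating $V_t=hV$ once gives $|Yh|\le2\kappa$, and differentiating twice gives $|Y^2h|\le8\kappa^2$. Thus $|\partial_s^2h|\le8\kappa^2$ for $|s|\le3R$. As $h\ge0$ and $|2s'-s|\le3R$,
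\[
h(s,t)\le h(s,t)+h(2s'-s,t)\le2h(s',t)+8\kappa^2(s-s')^2 .
\]
The same holds for $1-h$, whence (c). For (d), substitute $\eta=h(s,t)-h(s,t')$ at fixed $s$.
\end{proof}

\section{The $L^1$ inequality associated to $L$}\label{sec.L1}

\subsection{Estimates on one orbit}
We keep the notations of Section~\ref{sec.orbit}.

\begin{Lemma}\label{lem.leaf}
Assume that $\Lambda:=\Lambda(3r,T)$ is finite. There is an absolute constant $C_0$, independent in particular of $R$, such that every smooth $u$ supported in the interior of $\Sigma$ satisfies
\[
\int_\Sigma|u|\le C_0(T+\Lambda)\int_\Sigma|\ell u|,\qquad \int_\Sigma\beta|u|\le C_0\log R\int_\Sigma|\ell u| .
\]
\end{Lemma}

\begin{proof}
Let $p=(s,t)$ be an interior point of $\Sigma$. If $d(p)=0$, then $\beta(s,\cdot)$ vanishes on $[-T,t]$ or on $[t,T]$. Hence $\beta(p)=0$ and $|u(p)|\le\int_{-T}^T|\ell u(s,t')|\,dt'$. These points contribute at most $2T\int|\ell u|$ to the first integral and nothing to the second. From now on $d(p)>0$, and we write $\zeta=z(p)$.

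\emph{Step 1: a Cauchy formula.} If $w\in\C$ is not in $z([-R,R]\times[t_1,t_2])$, then $\ell[(z-w)^{-1}]=0$ on that rectangle. Since $z_{st}=-i(\beta z_s)_s$, an integration by parts in $s'$ gives
\begin{equation}\label{stokes}
\frac{d}{dt'}\int\frac{u\,z_s}{z-w}(s',t')\,ds'=\int\frac{\ell u\;z_s}{z-w}(s',t')\,ds',\qquad t_1\le t'\le t_2 .
\end{equation}
By Lemma \ref{lem.geo}(b), for $\delta>0$ we may use \eqref{stokes} with $w=\zeta+i\delta$ on $[t,T]$, and with $w=\zeta-i\delta$ on $[-T,t]$. We obtain
\begin{multline*}
\int\Big[\frac{u\,z_s}{z-\zeta-i\delta}-\frac{u\,z_s}{z-\zeta+i\delta}\Big](s',t)\,ds'\\
=-\int_{\Sigma\cap\{t'>t\}}\frac{\ell u\;z_s}{z-\zeta-i\delta}-\int_{\Sigma\cap\{t'<t\}}\frac{\ell u\;z_s}{z-\zeta+i\delta}.
\end{multline*}
As $\delta\to0$, the left side tends to $2\pi i\,u(p)$, by the Plemelj jump relation on the smooth curve $z(\cdot,t)$. On the right, the denominators have modulus at least $\frac12D(p,q)$. The function $1/D(p,\cdot)$ is integrable on $\Sigma$, because
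\[
\int_{-R}^R\frac{ds'}{D(p,q)}\le2\log\Big(1+\frac{2R}{|h(s,t)-h(s,t')|}\Big),
\]
and this is integrable in $t'$ by \eqref{ratio}, since $d(p)>0$ and $\Lambda<\infty$. Dominated convergence yields
\begin{equation}\label{cauchy}
u(p)=-\frac1{2\pi i}\int_\Sigma\frac{\ell u\;z_s}{z-\zeta}.
\end{equation}

\emph{Step 2: reflection of the pole.} Put
\[
\zeta^*=\begin{cases}z(s,-T)+i\,d(p)&\text{if }h(p)\le\frac12,\\ z(s,T)-i\,d(p)&\text{if }h(p)>\frac12.\end{cases}
\]
By Lemma \ref{lem.geo}(a),(b) we have $|\zeta-\zeta^*|\le3d(p)$, and $|z-\zeta^*|\ge\frac12d(p)$ on all of $\Sigma$. Consequently $|z-\zeta|\le7|z-\zeta^*|$ on $\Sigma$. Formula \eqref{stokes} on $[-T,T]$ shows that $\int_\Sigma\ell u\,z_s/(z-\zeta^*)=0$. We may therefore replace the kernel $1/(z-\zeta)$ in \eqref{cauchy} by
\[
\frac1{z-\zeta}-\frac1{z-\zeta^*}=\frac{\zeta-\zeta^*}{(z-\zeta)(z-\zeta^*)} .
\]
Using Lemma \ref{lem.geo}(a) we conclude that
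\begin{equation}\label{kernel}
|u(p)|\lesssim\int_\Sigma k(p,q)\,|\ell u(q)|\,dq,\qquad k(p,q)=\min\Big\{\frac1{D(q,p)},\frac{d(p)}{D(q,p)^2}\Big\}.
\end{equation}

\emph{Step 3: integration of the kernel.} Fix an interior point $q=(s',t')$, and let $a(t)=|h(s',t)-h(s',t')|$, so that $D(q,p)=|s-s'|+a(t)$. By Lemma \ref{lem.geo}(c),
\[
k(p,q)\le2\min\Big\{\frac1{|s-s'|+a(t)},\frac{d(s',t)}{(|s-s'|+a(t))^2}\Big\}+8\kappa^2 .
\]
The integral in $s$ of this minimum is $0$ if $d(s',t)=0$, and is at most $2+2\log^+(d(s',t)/a(t))$ otherwise. Since $d(s',t)\le d(q)+a(t)$ and $R\kappa^2\le1$, we get
\[
\int_\Sigma k(p,q)\,dp\lesssim T+\int_{-T}^T\log^+\frac{d(q)}{a(t)}\,dt\le T+\Lambda .
\]
Also $k(p,q)\le4/D(p,q)$, so Lemma \ref{lem.geo}(d) gives $\int_\Sigma\beta(p)k(p,q)\,dp\lesssim\log R$. Both inequalities now follow from \eqref{kernel} and Tonelli's theorem.
\end{proof}

We now fix once and for all an absolute constant $R\ge2$ such that
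\begin{equation}\label{R}
48\,C_0\log R\le R .
\end{equation}

\subsection{Sufficiency of condition (L)}

\begin{Proposition}\label{prop.suff}
If $(r,T)$ is admissible and $\Lambda(3r,T)<\infty$, then every $\varphi\in\calD(Q_{r,T})$ satisfies
\[
\|\varphi\|_1\lesssim\big(T+\Lambda(3r,T)\big)\,\|L\varphi\|_1 .
\]
\end{Proposition}

\begin{proof}
Take $\chi\in\calD((-1,1))$ with $0\le\chi\le1$, $\chi=1$ on $[-\frac12,\frac12]$ and $|\chi'|\le3$. For $x\in G\cap B_{2r}$ we apply Lemma \ref{lem.leaf} to
\[
u_x(s,t)=\chi(s/R)\,\varphi(\Phi_sx,t),\qquad|\ell u_x|(s,t)\le\Big(|L\varphi|+\frac3R\,\beta|\varphi|\Big)(\Phi_sx,t),
\]
and we integrate with respect to $x$. If $F\ge0$ is measurable on $G$ and vanishes outside $B_r$, then \eqref{flow} gives, for $|s|\le R$,
\[
\frac12\int_GF\le\int_{G\cap B_{2r}}F(\Phi_sx)\,dx\le2\int_GF .
\]
Let $G'=G\times(-T,T)$, $I=\int_{G'}\beta|\varphi|$ and $J=\|L\varphi\|_1$. Note that $I$ is finite, because $\int_{-T}^T\beta\,dt=1$. The second inequality of Lemma \ref{lem.leaf} gives
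\[
\frac R2\,I\le C_0\log R\cdot4R\Big(J+\frac{3I}R\Big).
\]
By \eqref{R} this implies $3I/R\le\frac12(J+3I/R)$, that is, $3I/R\le J$. The first inequality of Lemma \ref{lem.leaf} then gives
\[
\frac R2\int_{G'}|\varphi|\le C_0\big(T+\Lambda(3r,T)\big)\cdot8RJ .
\]
On $Q_{r,T}\setminus G'$ we have $L\varphi=\partial_t\varphi$, so the integral of $|\varphi|$ over this set is at most $2TJ$.
\end{proof}

\subsection{Necessity of condition (L)}

\begin{Proposition}\label{prop.nec}
If $(r,T)$ is admissible and $\|\varphi\|_1\le C_1\|L\varphi\|_1$ for all $\varphi\in\calD(Q_{3r,T})$, then $\Lambda(r,T)\lesssim C_1+T$.
\end{Proposition}

\begin{proof}
Points $x\notin G$ do not contribute to $\Lambda(r,T)$. Fix $x\in G\cap B_r$, use the notations of Section~\ref{sec.orbit}, and let $\Sigma_1=[-1,1]\times[-T,T]$. We first show that
\begin{equation}\label{leafnec}
\int_{\Sigma_1}|u|\le4C_1\int_{\Sigma_1}|\ell u|
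\end{equation}
for smooth $u$ supported in the interior of $\Sigma_1$.

Let $H$ be the affine hyperplane through $x$ orthogonal to $V(x)$. By \eqref{flow}, the curve $s\mapsto\Phi_sx$ is injective on $[-1,1]$. Along it, the Jacobian of $(s,x')\mapsto\Phi_sx'$, $x'\in H$, has modulus between $\frac12|V(x)|$ and $2|V(x)|$. This map is thus a diffeomorphism near $[-1,1]\times\{x\}$, and in the coordinates $(s,x',t)$ we have $L=\partial_t+i\beta\partial_s$. Apply the hypothesis to $u(s,t)\psi((x'-x)/\delta)$, where $\psi\ne0$ is a test function, divide by $\delta^{n-1}$ and let $\delta\to0$. This gives \eqref{leafnec}. (If $n=1$ there is no variable $x'$.)

Now let $q=(0,t_0)$ be such that $\varepsilon:=d(q)>0$, and put
\[
\rho(p)=|z(p)-z(q)|,\qquad a(t)=|h(0,t)-h(0,t_0)| .
\]
For $p=(s,t)$, Lemma \ref{lem.geo}(a) gives $\frac12(|s|+a(t))\le\rho(p)\le2(|s|+a(t))$. In particular $\rho\ge\varepsilon/2$ on $\partial\Sigma_1$. Fix a smooth $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\delta<\varepsilon/16$ let
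\[
F(w)=\frac{\theta(8|w|/\varepsilon)-\theta(|w|/\delta)}{w},\qquad u=F(z-z(q))\quad\text{on }\Sigma_1 .
\]
The function $u$ is smooth and supported in $\{\rho\le\varepsilon/4\}$, hence in the interior of $\Sigma_1$. Since $\ell z=0$ and $\ell\bar z=2i\beta\bar z_s$,
\[
|\ell u|\lesssim\beta\,\big(\varepsilon^{-2}\mathbf 1_{\{\rho\le\varepsilon/4\}}+\delta^{-2}\mathbf 1_{\{\rho\le2\delta\}}\big).
\]
By Lemma \ref{lem.geo}(a),(d) we have $\int\beta\,\mathbf 1_{\{\rho\le\lambda\}}\lesssim\lambda^2$ for every $\lambda>0$. Hence $\int|\ell u|\lesssim1$. On the other hand $|u|=1/\rho$ where $2\delta\le\rho\le\varepsilon/8$. Letting $\delta\to0$ in \eqref{leafnec}, we find
\[
2\int_{-T}^T\log^+\frac{\varepsilon}{16\,a(t)}\,dt=\iint_{\{|s|+a(t)\le\varepsilon/16\}}\frac{ds\,dt}{|s|+a(t)}\lesssim C_1 .
\]
In view of \eqref{ratio}, this proves the proposition.
\end{proof}

\section{Towards Theorem \ref{mainthm}}\label{sec.main}

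It remains to turn bounded solutions into continuous ones.

\begin{Lemma}\label{lem.smooth}
Assume that $L$ satisfies \textup{(P)} at the origin, and let $U$ be a ball. There are a smaller ball $U'$ and $C>0$ with the following property. If $w\in L^\infty(U)$, $Lw=f\in C(U)$ and $\varepsilon>0$, then there is $v\in C^\infty(\overline{U'})$ such that
\[
\|v\|_{L^\infty(U')}\le C\|w\|_\infty,\qquad\|Lv-f\|_{L^\infty(U')}\le\varepsilon .
\]
\end{Lemma}

\begin{proof}
Choose $\rho>0$ such that $\overline{Q_{\rho,\rho}}\subset U$, with $LZ=0$ and $\|Z_x-I\|\le\frac1{10}$ on this set. There we have
\begin{equation}\label{gauss}
\operatorname{Re}[Z(x,t)-Z(x',t)]^2\ge\tfrac12|x-x'|^2 .
\end{equation}
Let $J=\det Z_x$. For $\tau>0$ and bounded $g$ on $Q_{\rho,\rho}$, vanishing for $x$ outside a compact subset of $B_\rho$, define as in \cite{BT}
\[
E_\tau g(x,t)=\Big(\frac\tau\pi\Big)^{n/2}\int e^{-\tau[Z(x,t)-Z(x',t)]^2}g(x',t)J(x',t)\,dx' .
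\]
By \eqref{gauss}, $\|E_\tau g\|_\infty\le C\|g\|_\infty$ with $C$ independent of $\tau$.

The exponential is annihilated by $\partial_t+ib(x,t)\cdot\nabla_x+ib(x',t)\cdot\nabla_{x'}$. Moreover $\partial_tJ+i\diver_x(bJ)=0$, because the form
\[
dZ_1\wedge\dots\wedge dZ_n=J\,(dx_1-ib_1dt)\wedge\dots\wedge(dx_n-ib_ndt)
\]
is closed. An integration by parts then gives $LE_\tau g=E_\tau Lg$ for smooth $g$. By Friedrichs' lemma this remains true when $g$ and $Lg$ are merely bounded.

Take $\chi\in\calD(B_\rho)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{\rho/2}$, and set $w_\tau=E_\tau(\chi w)$. Then
\[
Lw_\tau=E_\tau(\chi f)+E_\tau(wL\chi).
\]
As $\tau\to\infty$, the last term tends to $0$ uniformly on $Q_{\rho/4,\rho/2}$, by \eqref{gauss}. The first one tends to $f$ uniformly on the same set. To see this, substitute $x'=x+\eta/\sqrt\tau$ and use the identity $\det A\int e^{-[A\eta]^2}d\eta=\pi^{n/2}$, which holds for complex matrices with $\|A-I\|\le\frac1{10}$ by analytic continuation.

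Let $U'$ be the ball of radius $\rho/8$, and fix $\tau$ such that $|Lw_\tau-f|\le\varepsilon/2$ a.e.\ on $Q_{\rho/4,\rho/2}$. The gradient $\nabla_xw_\tau$ is bounded. Hence, for a standard mollifier $\eta_\delta$, we have $L(w_\tau*\eta_\delta)-(Lw_\tau)*\eta_\delta=O(\delta)$ uniformly on $U'$. Since $f$ is continuous, $v=w_\tau*\eta_\delta$ has the required properties for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Each of (i) and (ii) implies (iii). If (iii) holds, Lemma \ref{lem.baire} gives a ball $U$ such that
\[
\Big|\int f\varphi\Big|=\Big|\int u\,P^t\varphi\Big|\le C\|f\|_\infty\|P^t\varphi\|_1
\]
for $f\in C(\overline U)$ and $\varphi\in\calD(U)$. This is (iv). The Hahn--Banach theorem, applied to the functional $P^t\varphi\mapsto\int f\varphi$ on a subspace of $L^1(U)$, shows that (iv) implies (ii). So (ii), (iii) and (iv) are equivalent, and they imply (P) by Theorem \ref{thm.NT}(a).

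We may therefore assume (P) in the rest of the proof. We have $P^t=-(L+c')$ with $c'$ smooth. By Lemma \ref{lem.Z}(a), property (iv) is equivalent to the inequality $\|\varphi\|_1\le C\|L\varphi\|_1$ for test functions supported near the origin. By Propositions \ref{prop.suff} and \ref{prop.nec}, and the monotonicity of $\Lambda$, this is equivalent to (L). Thus (iv) and (v) are equivalent.

Finally we show that (ii) implies (i). By Lemma \ref{lem.Z}(a) we may take $P=L$. Let $U$ be as in (ii) and $U'$ as in Lemma \ref{lem.smooth}. Given $f\in C(\overline{U'})$ with $\|f\|_\infty\le1$, extend it continuously to $\overline U$ with the same norm, solve $Lw=f$ by (ii), and apply Lemma \ref{lem.smooth} with $\varepsilon=\frac12$. Lemma \ref{lem.iter}(a) then gives (i) on $U'$.
\end{proof}

As in \cite{BHS,HS}, solvability yields a similarity principle. Here it holds in every dimension, with a bounded exponent.

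\begin{Corollary}
Let $L$ satisfy \textup{(P)} and \textup{(L)} at the origin. If $w$ and $Lw$ are bounded and $|Lw|\le C|w|$ a.e., then near the origin $w=e^gw_0$, where $g$ and $w_0$ are bounded and $Lw_0=0$.
\end{Corollary}

\begin{proof}
Write $Lw=fw$ with $f$ bounded, and solve $Lg=f$ with $g$ bounded. The mollifications $g_\delta$ of $g$ are uniformly bounded, and $g_\delta\to g$, $Lg_\delta\to f$ in $L^1_{\rm loc}$ by Friedrichs' lemma. Hence $L(e^{-g_\delta}w)=e^{-g_\delta}w\,(f-Lg_\delta)\to0$, so $L(e^{-g}w)=0$.
\end{proof}

\section{Application: operators of principal type in the plane}\label{sec.plane}

Let $P$ be as in Theorem \ref{thm.plane} and put $k=m-1$. Principal symbols are normalized so that $\partial_j$ has symbol $\xi_j$. By a \emph{form} we mean a homogeneous polynomial in $\xi$ whose coefficients are smooth near $y=0$. We have
\[
p=\ell_1\cdots\ell_K\,e,\qquad\ell_j=\xi_2-\lambda_j(y)\xi_1,
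\]
where $e$ is an elliptic form of degree $m-K$. Set
\[
q_j=p/\ell_j,\qquad\Gamma=(\partial_1+i\partial_2)^k,\qquad\gamma=(\xi_1+i\xi_2)^k .
\]
For small $y$, neither $q_j$ nor $\gamma$ vanishes at $\xi=(1,\lambda_j(y))$. The characteristic sets of the $\ell_j$ are disjoint, and (P) is invariant under multiplication of the symbol by a nonvanishing factor \cite[Section 26.4]{Ho}. Hence $P$ satisfies (P) near the origin if and only if every $L_j$ does.

Below, $\Rem$ denotes a differential operator of order at most $k-1$, which may change at each occurrence.

\begin{Lemma}\label{lem.div}
For each $j$ there are smooth functions $c_j,c_j',\tilde c_j$, differential operators $Q_j,Q_j'$ with principal symbol $q_j$, and a differential operator $\Gamma_j$ with principal symbol $\gamma$, such that near the origin
\begin{gather}
P=Q_j(L_j+c_j)+\Rem=(L_j+c_j')Q_j'+\Rem,\label{d1}\\
(L_j+\tilde c_j)\Gamma=\Gamma_j(L_j+c_j)+\Rem .\label{d2}
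\end{gather}
Moreover every differential operator $H$ of order at most $k$ can be written as
\begin{equation}\label{d3}
H=a\Gamma+H'(L_j+c_j)+\Rem,
\end{equation}
with $a$ smooth and $H'$ of order at most $k-1$.
\end{Lemma}

\begin{proof}
Let $q$ be $q_j$ or $\gamma$. Every form $\sigma$ of degree $k$ can be written as $aq+\ell_j\sigma'$, with $a=\sigma(1,\lambda_j)/q(1,\lambda_j)$ and $\sigma'$ a form of degree $k-1$.

Take an operator $Q$ with principal symbol $q_j$, and apply this with $q=q_j$ to the symbol of order $k$ of $P-QL_j$. We get $P-QL_j=Qc_j+H'L_j+\Rem$ with $H'$ of order at most $k-1$. This is the first identity in \eqref{d1}, with $Q_j=Q+H'$. The second follows in the same way from $P-L_jQ$. The choice $q=\gamma$ gives \eqref{d3}. Applying \eqref{d3} to $H=L_j\Gamma-\Gamma(L_j+c_j)$ gives \eqref{d2}, with $\tilde c_j=-a$ and $\Gamma_j=\Gamma+H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.plane}]
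Clearly (i) implies (ii).

Assume (ii). By Lemma \ref{lem.baire} and Theorem \ref{thm.NT}(a), $P$ satisfies (P), and so does each $L_j$. Let $U$ be a small ball and let $f\in C(\overline U)$, $\|f\|_\infty\le1$. Lemma \ref{lem.baire} gives a solution $u$ of \eqref{eq} with $\|u\|_{W^{k,\infty}(U)}\le C$. By \eqref{d1},
\[
(L_j+c_j')Q_j'u-f=-\Rem u .
\]
Here $Q_j'u$ is bounded and $\Rem u$ is Lipschitz, with bounds independent of $f$. By Theorem \ref{thm.NT}(b) and Lemma \ref{lem.iter}(b), $L_j+c_j'$ has property (iii) of Theorem \ref{mainthm}. Hence $L_j$ satisfies (P) and (L).

Assume now (iii). Let $\psi_j(y)$ be the value of $\gamma/q_j$ at $\xi=(1,\lambda_j(y))$. The form $\gamma-\sum_j\psi_jq_j$ vanishes at each of these $K$ points. Therefore
\begin{equation}\label{interp}
\gamma=\sum_{j=1}^K\psi_jq_j+\sigma\,\ell_1\cdots\ell_K,
\end{equation}
where $\sigma$ is a form of degree $k-K$, and $\sigma=0$ if $K=m$. Choose a ball $U_0$ so small that all the above holds near $\overline{U_0}$, that each $L_j+\tilde c_j$ has property (i) of Theorem \ref{mainthm} on $U_0$, and that Theorem \ref{thm.NT}(b) applies to $P$ on $U_0$. Let $U$ be a ball of smaller radius.

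We write $S_{-\nu}$ for any properly supported classical pseudodifferential operator of order at most $-\nu$ in $U_0$ which does not depend on $f$. An operator $S_{-1}$ maps $L^\infty(U_0)$ continuously into $W^{1,4}(U)\subset C^{1/2}(\overline U)$. Let $\Gamma^{-1}$ and $\Gamma_j^{-1}$ be properly supported parametrices. Let $H_0$ be a properly supported operator of order $-m$ with principal symbol $\sigma/(e\gamma)$.

Given $f\in C(\overline U)$ with $\|f\|_\infty\le1$, extend it continuously to $\overline{U_0}$ with the same norm. Solve
\[
(L_j+\tilde c_j)w_j=\psi_jf\quad\text{in }U_0,\qquad w_j\in C(\overline{U_0}),\quad\|w_j\|_\infty\le C,
\]
and put $u_j=\Gamma^{-1}w_j$ and $u=H_0f+\sum_ju_j$. From \eqref{d2} we get $\Gamma_j(L_j+c_j)u_j=\psi_jf+S_{-1}w_j$, and thus
\begin{equation}\label{Luj}
(L_j+c_j)u_j=\Gamma_j^{-1}(\psi_jf)+S_{-k-1}w_j .
\end{equation}

If $|\alpha|\le k$, then \eqref{d3} and \eqref{Luj} give $\partial^\alpha u_j=aw_j+S_{-1}f+S_{-1}w_j$, while $\partial^\alpha H_0f=S_{-1}f$. So $u\in C^k(\overline U)$, with a bound independent of $f$. Next, \eqref{d1} and \eqref{Luj} give
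\[
Pu=\Big(PH_0+\sum_jQ_j\Gamma_j^{-1}\psi_j\Big)f+\sum_jS_{-1}w_j .
\]
By \eqref{interp}, the operator in parentheses has order $0$ and principal symbol $1$. Hence $Pu-f$ is bounded in $C^{1/2}(\overline U)$, independently of $f$. Lemma \ref{lem.iter}(b) now gives (i).
\end{proof}

\section{Application: quasianalytic and flat coefficients}\label{sec.qa}

Let $\mu=(\mu_k)$ be a nondecreasing, logarithmically convex sequence with $\mu_0=1$ and $\sup_{k\ge1}(\mu_{k+1}/\mu_k)^{1/k}<\infty$. The \emph{Denjoy--Carleman class} $C_\mu$ consists of the smooth functions that satisfy, on each compact set, bounds of the form $|\partial^\alpha f|\le A^{1+|\alpha|}\alpha!\,\mu_{|\alpha|}$. It is \emph{quasianalytic} if its germs are determined by their Taylor series. Otherwise it contains nonzero test functions.

The class is stable under products, reciprocals, differentiation, composition and the implicit function theorem \cite[Section 4]{BM}, and under solving ordinary differential equations \cite{K}. So for an operator with coefficients in $C_\mu$, the normal form \eqref{normal} and the characteristic vector fields may be taken in $C_\mu$.

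We use the resolution theorem of Bierstone and Milman \cite[Theorem 5.9]{BM} in the following form. Let $C_\mu$ be quasianalytic, and let $F\not\equiv0$ be a real germ of class $C_\mu$ at $0\in\R^n$. Then there is a proper surjective $C_\mu$ map $\pi$, from a $C_\mu$ manifold onto a neighborhood of $0$, such that near each point, in suitable $C_\mu$ coordinates, $F\circ\pi$ is a monomial times a nonvanishing function.

\begin{Proposition}\label{prop.qa}
If $b$ belongs to a quasianalytic class $C_\mu$, then \textup{(L)} holds at the origin.
\end{Proposition}

\begin{proof}
Let $g=|b|^2$ and $g_k(x)=\partial_t^kg(x,0)$. The ring of formal power series is Noetherian. So there is $K$ such that the Taylor series at $0$ of every $g_k$ lies in the ideal generated by those of $g_0,\dots,g_K$. If this ideal is zero, then $b=0$ near the origin and there is nothing to prove. Otherwise let $\pi$ resolve $F=\sum_{k\le K}g_k^2$.

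Take coordinates $\eta$ centered at a point of $\pi^{-1}(0)$ in which $F\circ\pi$ is a monomial times a nonvanishing function. As $F\ge0$, the monomial is a square $\eta^{2\alpha}$. For $k\le K$ we have $|g_k\circ\pi|\le C|\eta^\alpha|$, so the Taylor series of $g_k\circ\pi$ is divisible by $\eta^\alpha$. By the choice of $K$, the same is true for every $k$. It is therefore true for the Taylor series of $\tilde g(\eta,t)=g(\pi(\eta),t)$ at $(0,0)$. By quasianalyticity, $\partial_{\eta_i}^j\tilde g$ vanishes on $\{\eta_i=0\}$ near $(0,0)$ whenever $j<\alpha_i$. Hence $\tilde g=\eta^\alpha g^\sharp$ with $g^\sharp$ smooth. Since
\[
\sum_{k\le K}\big(\partial_t^kg^\sharp(\eta,0)\big)^2=\eta^{-2\alpha}F(\pi(\eta))
\]
does not vanish at $\eta=0$, there is $k\le K$ such that $\partial_t^kg^\sharp$ is bounded away from zero near $(0,0)$.

The map $\pi$ is proper and surjective, so finitely many of these coordinate neighborhoods cover the preimage of a ball $B_r$. We obtain $T\in(0,\frac12)$ and $c_1,C_1>0$ with the following property. For each $x\in B_r$ there are $\lambda\ge0$, $k\le K$ and a smooth real function $\phi$ on $[-T,T]$ such that
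\[
|b(x,t)|^2=\lambda|\phi(t)|,\qquad|\phi|\le C_1,\qquad|\phi^{(k)}|\ge c_1 .
\]
Let $I\subseteq[-T,T]$ be an interval and let $\delta=|I|/(k+1)$. The $k$-th difference of $\phi$ with step $\delta$ has modulus at least $c_1\delta^k$. Integrating it over the initial subinterval of length $\delta$, we get $2^k\int_I|\phi|\ge c_1\delta^{k+1}$. Since $|b|\ge(\lambda/C_1)^{1/2}|\phi|$, it follows that
\[
W(x;t,t')\ge c_2\sqrt\lambda\,|t-t'|^{K+1},\qquad d_T(x,t)\le\sqrt{C_1\lambda},
\]
with $c_2>0$ independent of $x$. Hence $\Lambda(r,T)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.qa}]
The quasianalytic case follows from Proposition \ref{prop.qa} and Theorems \ref{mainthm} and \ref{thm.plane}.

Suppose that $C_\mu$ is not quasianalytic. Squaring and translating a real test function of the class, we find $\theta\ge0$ in $C_\mu(\R)$ with $\min\supp\theta=0$. Let
\[
b(x,t)=\theta(t-x)+\theta(-t-x).
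\]
Since $b\ge0$, the field $\partial_t+ib\,\partial_x$ satisfies (P). Given $r,T>0$, take $0<x<\min\{r,T\}$. Then $W(x;0,t')=0$ for $|t'|\le x$, while $d_T(x,0)=\int_0^{T-x}\theta>0$. Thus $\Lambda(r,T)=\infty$ for all $r,T$, and (L) fails.
\end{proof}

We end with the examples announced in the introduction.

\begin{Example}
Let $L=\partial_t+ib(t)\partial_x$ with $b\ge0$ smooth, so that (P) holds.

(a) If $b$ is nondecreasing, then $Lu=f$ is continuously solvable near the origin, however flat $b$ may be. Indeed $t\mapsto W(0;-T,t)$ is convex and vanishes at $-T$. This gives $W(0;t,t')\ge d_T(0,t)\,|t-t'|/(2T)$, so (L) holds.

(b) Let $b$ be even, and positive and nondecreasing for $t>0$. Then $Lu=f$ is continuously solvable near the origin if and only if $\log b$ is integrable near $0$. Sufficiency follows from $W(0;t,t')\ge\frac12|t-t'|\,b(|t-t'|/4)$. Necessity follows from $W(0;0,t')\le Tb(t')$ and $d_T(0,0)>0$. For $b(t)=e^{-1/|t|^\alpha}$ the condition is $\alpha<1$.
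\end{Example}

\end{document}
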